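# Anderson localization on $\mathbb Z^d$ without regularity, moment or stationarity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove spectral and strong dynamical localization for the Anderson model on $\mathbb Z^d$ at large disorder, at extreme energies, and at the bottom of the spectrum. The site potentials are independent and uniformly non-degenerate. They need not be identically distributed, and they need no modulus of continuity and no moment. In particular, every non-atomic single-site law gives localization of the whole spectrum at large coupling, in every dimension.

## 1. Results

Let $H=-\Delta+V$ on $\ell^2(\mathbb Z^d)$, $d\ge1$, where $-\Delta=2d-A$ and $A$ is the adjacency operator. It is self-adjoint on the domain of $V$. We assume that the real random variables $V_x$ are independent and that, for some $\delta\in(0,1)$,
$$\mathbb P(a\le V_x\le a+\delta)\le1-\delta\qquad\text{for all }x\in\mathbb Z^d,\ a\in\mathbb R.\tag{ND}$$
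Every non-constant i.i.d. potential satisfies (ND).

We say that $H$ is *localized on* $I\subset\mathbb R$ if there are $m,\gamma,C>0$ such that:

**(L1)** Almost surely the spectrum in $I$ is pure point, and every eigenfunction with eigenvalue in $I$ satisfies $|\psi(x)|\le C_\psi e^{-m|x|}$.

**(L2)** For all $x,y$,
$$\mathbb E\sup_{|f|\le1}|\langle\delta_x,f(H)1_I(H)\delta_y\rangle|\le Ce^{-|x-y|^\gamma}.$$

**Theorem 1.** There are $\varepsilon,E_0>0$, depending only on $d$ and $\delta$, such that the following hold under (ND).

**(a)** $H$ is localized on $I=\{E:\ \sup_x\mathbb P(|V_x-E|\le4d+2)\le\varepsilon\}$.

**(b)** If all $V_x\ge0$, then $H$ is localized on $I=[0,E_0]$.

The constants $m,C$ depend only on $d,\delta$, and $\gamma$ depends only on $d$.

**Corollary 2.** Let the $V_x$ be i.i.d. with an arbitrary law $\mu$ that is not a point mass.

1. There is $\varepsilon_d>0$ such that, if all atoms of $\mu$ have mass less than $\varepsilon_d$, then $-\Delta+gV$ is localized on $\mathbb R$ for all large $g$.
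2. $H$ is localized on $\{|E|\ge E_1\}$ for some $E_1=E_1(\mu)$.
3. If $\operatorname{supp}\mu$ is bounded below, then $H$ is localized near the bottom of its spectrum.

*Proof.* As $s\downarrow0$, $\sup_a\mu([a,a+s])$ decreases to the largest mass of an atom. So part 1 follows from (a) with $\delta=1/2$. Part 2 follows from (a) and tightness of $\mu$. Part 3 is (b) after a shift. ∎

### Previous results

*Large disorder and extreme energies.* Localization is known for bounded densities [FS, FMSS, AM] and for Hölder continuous laws [CKM]. At large disorder, [CKM] also treats bounded laws with a Hölder continuous component. The scheme of [DK] covers log-Hölder continuous laws of high order. For discrete laws in general dimension, Imbrie [I] treated the uniform law on $N\gg1$ equally spaced points, with a power-law bound in place of (L2). Li [Li] treated the symmetric Bernoulli law on $\mathbb Z^2$ away from finitely many energies. The recent preprint [O] on $\mathbb Z^2$ at every disorder concerns the uniform density.

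*Bottom of the spectrum.* After the continuum result of Bourgain and Kenig [BK], the lattice Bernoulli model was solved for $d=2$ by Ding and Smart [DS] and for $d=3$ by Li and Zhang [LZ]. Li, Liu and Zhang [LLZ] recently solved it in all dimensions. Their result covers i.i.d. compactly supported laws, and their dynamical bound controls a sufficiently small power of each position moment. Hurtado [H1, H2] treated non-identically distributed, uniformly bounded potentials for $d=2,3$.

*Dimension one.* Gorodetski and Kleptsyn [GK] proved localization at all energies for bounded non-stationary potentials. Zieber [Z] extended this to potentials with a uniformly bounded fractional moment.

### What is new

Part (a) removes all regularity assumptions at large disorder and at extreme energies. Part (b) removes boundedness and stationarity from [LLZ], and it removes boundedness and the restriction $d\le3$ from [H1, H2]. The bound (L2) improves on these works even for the Bernoulli model. We make no claim about the whole spectrum when the law has a large atom.

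### Method

Our proof resembles in outline the strategy of [Z], which goes back to Jitomirskaya and Zhu [JZ]. One first proves a fixed-energy estimate that is uniform over non-identical laws. One then applies it near one point, at a short list of energies computed from an independent box around another point.

In [Z], the estimate comes from transfer matrices and the list is the spectrum of the box. Here both are different.

* The fixed-energy estimate bounds the resolvent only on a random set of *free sites*. Resonances are screened by closed shells of free sites (Sections 3–5).
* The list consists of complex energies. If a solution has two distant peaks, each list contains a better approximation to its energy than the other list does. This is a contradiction (Section 6).

The hierarchy of clusters is from [FS], and free sites are from [BK]. Removing resonances one annulus at a time by Schur complements is an idea of [I]. We use neither a Wegner estimate nor quantitative unique continuation.

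## 2. Preliminaries

We write $|x|$ for the $\ell^1$ norm, $Q(x,r)$ for the ball of radius $r$, and $\partial\Omega$ for the outer vertex boundary. The operator $H_\Lambda$ is the restriction of $H$ to $\ell^2(\Lambda)$. For $\operatorname{Im}z>0$, the resolvent $G_\Lambda=(H_\Lambda-z)^{-1}$ is extended by zero. It equals its transpose.

Let $L_0$ be a large integer, and put
$$\alpha=3d+11,\qquad L_{k+1}=L_k^\alpha,\qquad M=(\log L_0)^{2d+3},\qquad t=\frac1{1280dM},\qquad m=\frac t{34}.$$
Until Section 7, constants $C$ depend on $d,\delta$ but not on $L_0$. We choose $L_0=L_0(d,\delta)$ large enough for the inequalities below. In particular, every fixed power of $M$ that occurs is at most $L_0^{1/2}$.

### Coins

We use a Bernoulli decomposition in the spirit of [AGKW]. Let $T$ be the quantile function of $V_x$ and let $p=\delta/4$. By (ND), $T(1-p)-T(p)>\delta$. Let $c$ be the midpoint of these two values. Partition $(0,1)$ into
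$$U_{10}=(0,\tfrac p2],\qquad U_{11}=\{u\in(p,1-p):T(u)\ge c\}\cup[1-p,1-\tfrac p2),$$
$$U_{20}=(\tfrac p2,p]\cup\{u\in(p,1-p):T(u)<c\},\qquad U_{21}=[1-\tfrac p2,1).$$

Choose $i\in\{1,2\}$ with probability $|U_{i0}|+|U_{i1}|$. Given $i$, make the following choices independently. For $e=0,1$, let $V_x^e$ be the value of $T$ at a uniform point of $U_{ie}$. Let the *coin* $\xi_x$ equal $e$ with probability proportional to $|U_{ie}|$.

Then $V_x^{\xi_x}$ has the law of $V_x$, so we take $V_x=V_x^{\xi_x}$. Put $\sigma_x=(i,V_x^0,V_x^1)$ and $\omega_x=(\sigma_x,\xi_x)$, independently over $x$. By construction,
$$V_x^1-V_x^0\ge\delta/2,\qquad \mathbb P(\xi_x=e\mid\sigma_x)\ge\delta/8,\qquad \mathbb P(V_x^e\in\cdot)\le\tfrac8\delta\,\mathbb P(V_x\in\cdot).\tag{1}$$

### The initial scale

Put $Z_0=(10\mathbb Z)^d$ and
$$\mathcal U=\{z:\operatorname{Im}z>0,\ \operatorname{dist}(\operatorname{Re}z,I)<1/M\}.$$
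We define a set $B_0=B_0(z)$ such that, for $z\in\mathcal U$:

**(I1)** $\|G_\Lambda\|\le M/2$ for every $\Lambda\subset B_0^c$ and all values of the coins outside $Z_0$.

**(I2)** $\mathbb P(x\in B_0)\le L_0^{-\alpha d-1}$. This event depends only on the $\sigma_b$ with $b\in Q(x,L_0)$ and on the coins in $Z_0\cap Q(x,L_0)$.

*Case (a).* Take $\varepsilon=\delta L_0^{-\alpha d-1}/16$ and
$$B_0=\{x:\min_e|V_x^e-\operatorname{Re}z|\le4d+1\}.$$
Then (I1) follows from $\|\Delta\|\le4d$, and (I2) follows from (1).

*Case (b).* Take $E_0=1/M$ and $s=(\log L_0)^2$. Let $B_0$ be the set of $x$ for which no $b\in Z_0\cap Q(x,s)$ has $V_b>\delta$. Then $\mathbb P(x\in B_0)\le(1-\delta)^{s/20}$, which gives (I2).

Join each $x\notin B_0$ to such a $b$ by a shortest path. For finitely supported $u$ vanishing on $B_0$,
$$|u(x)|^2\le2|u(b)|^2+2s\sum_{\text{path}}|\nabla u|^2.$$
Summing over $x$ gives $\|u\|^2\le Cs^{d+1}\langle u,Hu\rangle$. Thus $H_\Lambda\ge4/M$, which gives (I1).

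From now on the two cases are treated together.

## 3. A construction at fixed energy

For $Z\subset\mathbb Z^d$, call a bond *clear* if both endpoints are at distance at least $2$ from $Z$. Let $\rho_Z(x,y)$ be the least number of clear bonds on a path from $x$ to $y$. This is a pseudometric, and every bond leaving a $\rho_Z$-neighbourhood of a set is clear.

Fix $z$ with $\operatorname{Im}z>0$. Fix also a set $X$, either empty or a ball, and **replace $B_0$ by $B_0\cup X$**. In Sections 3–5 all probabilities are conditional on $\omega_X=(\omega_x)_{x\in X}$.

We construct decreasing sets $B_k$ of *deleted* sites and increasing sets $Z_k$ of *frozen* sites. The *free* sites are $F_k=(B_k\cup Z_k)^c$. Write $\rho_k=\rho_{Z_k}$.

**Step $k\to k+1$.** Put $L=L_k$, $n=L^{d+2}$ and $D=5L^{d+4}$. Link two points of $B_k$ if their distance is at most $L^{2d+8}$. The connected components are *clusters*. A cluster is *small* if it has at most $n$ points. For a small cluster $K$, set
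$$\Omega_j=\{x:\rho_k(x,K)\le j\},\qquad R_j=1_{\partial\Omega_j}A\,(G_{\Omega_j\setminus K}-G_{\Omega_j})\,A1_{\partial\Omega_j}.$$
Write $\Omega(K)$ and $R(K)$ for these objects at $j=nL^2$. Call $K$ *screened* if $\|R(K)\|_{HS}\le1/L$. Define
$$Z_{k+1}=Z_k\cup\bigcup_{K\text{ small}}\Omega(K),\qquad B_{k+1}=B_k\setminus\bigcup_{K\text{ screened}}K.$$

The matrix $R_j$ is complex symmetric and depends only on the potential in $\Omega_j$. Deleting $|K|$ sites changes a resolvent by an operator of rank at most $|K|$, so $\operatorname{rank}R_j\le n$. Comparing Schur complements onto $\Lambda\setminus\Omega_j$ shows that, for $\Lambda\supset\Omega_j$,
$$G_\Lambda=(H_{\Lambda\setminus K}-z+1_\Lambda R_j1_\Lambda)^{-1}\quad\text{on }(\Lambda\setminus\Omega_j)\times(\Lambda\setminus\Omega_j).\tag{2}$$
In particular, the inverse on the right exists.

**Lemma 3 (geometry).** We have $\rho_k(x,y)\ge|x-y|/4-L_k$. Consequently $\Omega_{nL^2+2}$ lies within distance $D$ of $K$, and it meets $B_k$ only in $K$.

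*Proof.* We prove by induction that $\rho_k(x,y)\ge c_k|x-y|-L_k$, where $c_0=1/2$ and $c_{k+1}=c_k-10/L_k\ge1/4$.

We use the following decomposition of a path relative to a family of balls. Follow the path until it meets a ball, jump to its last visit to that ball, discard the ball, and continue. No retained bond lies inside a ball.

For $k=0$, the non-clear bonds lie in balls of diameter $4$ at mutual distance at least $6$. A path with $s$ jumps costs at least $\max(|x-y|-4s,\ 6(s-1))$, which is at least $|x-y|/2-3$.

For the induction step, first take a path that stays within distance $\ell=L^{2d+7}$ of its starting point. It meets newly non-clear bonds from at most one cluster. These bonds lie in at most $n$ balls of radius $D+2$. Applying the induction hypothesis to the retained segments, we find that its cost is at least
$$c_k\big(|x-y|-n(2D+4)\big)-(n+1)L\ge c_k|x-y|-2nD.$$
Cut a general path whenever it first reaches distance $\ell$ from the previous cut. Since $2nD/\ell=10/L$ and $2nD\le L_{k+1}$, summing over the pieces proves the claim. ∎

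**Locality.** The status of a site $x$ after step $k\to k+1$ is determined by $(B_k,Z_k)$ in $Q(x,L_{k+1}-L_k)$ and by the screening tests of clusters with $\Omega(K)$ in that ball. Hence, for given $z$, membership of $x$ in $B_k$ and $Z_k$ depends only on $\omega$ and $X$ within $Q(x,L_k)$.

**Independence.** Let $\mathcal F_k$ record $\omega_X$, all the $\sigma_x$, and the coins revealed successively on $Z_0,\dots,Z_k$. Then $B_k$ and $Z_{k+1}$ are $\mathcal F_k$-measurable, and $X\subset B_k\cup Z_k$. Given $\mathcal F_k$, the coins on $F_k$ are therefore independent, and each takes either value with probability at least $\delta/8$.

We will use this consequence of the resolvent identity:

**(P)** If $T$ is invertible, $\|1_FT^{-1}1_F\|\le M'$, $W=1_FW1_F$ and $M'\|W\|<1$, then $T+W$ is invertible and
$$\|1_F(T+W)^{-1}1_F\|\le \frac{M'}{1-M'\|W\|}.$$

**Lemma 4 (stability).** Let $z\in\mathcal U$ and $\Lambda=(B_k\cup S)^c$, where $S\subset F_k$ is arbitrary. Keep $B_k$ and $Z_k$ fixed, and give the coins on $F_k$ arbitrary values. Then
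$$\|1_{F_k}G_\Lambda1_{F_k}\|\le M,\tag{3}$$
$$\|1_YG_\Lambda1_{Y'}\|\le2Me^{-t\rho_k(Y,Y')}\qquad(Y,Y'\subset F_k).\tag{4}$$

*Proof.* We prove (3) with a constant $M_k$, where $M_0=M/2$ and $M_{k+1}^{-1}=M_k^{-1}-L_k^{-1}$. Then $M_k\le M$ for all $k$. The case $k=0$ is (I1).

For the step, note that $F_{k+1}\subset F_k$, and apply (2) to all screened clusters at once. Outside the sets $\Omega(K)$, restoring these clusters amounts to adding $W=\bigoplus_K1_\Lambda R(K)1_\Lambda$. This operator is supported on $F_k$ and has norm at most $1/L_k$. Now use (P).

For (4) we use the Combes–Thomas argument. Let $f=t\min\{\rho_k(\cdot,Y'),\rho_k(Y,Y')\}$. Then $e^fH_\Lambda e^{-f}=H_\Lambda+W$, where $W$ is supported on clear bonds inside $\Lambda$. Thus $W=1_{F_k}W1_{F_k}$ and $\|W\|\le4dt\le1/(2M)$. Apply (P). ∎

## 4. Small clusters are screened

**Proposition 5.** Let $z\in\mathcal U$. Given $\mathcal F_k$, each small cluster is screened with probability at least $1-e^{-L_k}$.

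*Proof.* Write $F=F_k$, $\tau=1/(nL)$ and $\theta=e^{-\sqrt L}$. We write $a\lesssim b$ for $a\le M^Cb$, and $a\approx b$ if also $b\lesssim a$. Let $r_j\le n$ be the number of singular values of $R_j$ greater than $\tau$.

**Claim.** Let $j+L\le nL^2$. Then $r_{j+L}\le r_j$. If $r_j\ge1$, then, given $\mathcal F_k$ and the coins in $\Omega_j$, the inequality is strict with probability at least $L^{-1/2}$.

Assume the claim, and apply it to $2^{r_j}1_{\{r_j\ge1\}}$ along $j=0,L,2L,\dots$. This gives
$$\mathbb P(r_{nL^2}\ge1\mid\mathcal F_k)\le2^n(1-L^{-1/2}/2)^{nL}\le e^{-L}.$$
If $r_{nL^2}=0$, then $\|R(K)\|_{HS}\le\sqrt n\,\tau\le1/L$. So it remains to prove the claim.

**Step 1: passing from one shell to the next.** Put $r=r_j$, $\Omega'=\Omega_{j+L}$ and $\Gamma=\partial\Omega_{j+2}$. By Lemma 3 and the definition of clear bonds, $F$ contains $\partial\Omega_j$, the set $\Gamma$ with all its neighbours, and both endpoints of every bond leaving $\Omega'$.

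Takagi's factorization of a complex symmetric matrix gives
$$R_j=\sum_{i=1}^rs_i\phi_i\phi_i^{\mathsf T}+W,$$
where $s_i>\tau$, $W=W^{\mathsf T}$, $\|W\|\le\tau$, and everything is supported on $\partial\Omega_j$. These objects depend only on the potential in $\Omega_j$. Let $\Phi$ be the matrix with columns $\phi_i$, and set
$$T=H_{\Omega'\setminus K}-z,\qquad \tilde G=(T+W)^{-1},\qquad \Psi=\tilde G\Phi,\qquad J=\operatorname{diag}(s_i^{-1})+\Phi^{\mathsf T}\tilde G\Phi.$$
The operator $T^{-1}$ is a direct summand of the resolvent in Lemma 4 with $S=\partial\Omega'$. Hence (P) gives $\|1_F\tilde G1_F\|\le2M$. The same bound holds if one more free site is deleted.

Let $E=1_{\partial\Omega'}A1_{\Omega'}$. By (2), $T+R_j$ is invertible, and hence so is $J$. The Woodbury formula gives
$$R_{j+L}=E\big(T^{-1}-(T+R_j)^{-1}\big)E^{\mathsf T}=E(T^{-1}-\tilde G)E^{\mathsf T}+(E\Psi)J^{-1}(E\Psi)^{\mathsf T}.\tag{5}$$
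We have $T^{-1}-\tilde G=T^{-1}W'T^{-1}$, with $W'$ supported on $\partial\Omega_j$ and $\|W'\|\le2\tau$. By (4), the first term on the right of (5) has norm at most
$$2\tau(4dMe^{-t(L-1)})^2\le\tau/2.$$
The second term has rank at most $r$. Thus $r_{j+L}\le r$.

**Step 2: equality forces a scalar to be small.** Let $r\ge1$, and condition on all coins outside $\Gamma$. Call $\xi\in\{0,1\}^\Gamma$ *bad* if $r_{j+L}=r$, and *good* otherwise.

Let $\Psi_\Gamma$ be the restriction of $\Psi$ to $\Gamma$. On $O=\Omega'\setminus(\Omega_{j+2}\cup\Gamma)$, the columns of $\Psi$ solve the homogeneous equation. Hence $E\Psi=Y\Psi_\Gamma$ with $Y=EG_OA1_\Gamma$. By (4) with $S=\Gamma\cup\partial\Omega'$,
$$\|Y\|\le8d^2Me^{-t(L-4)}\le\theta.$$

If $\xi$ is bad, (5) shows that the $r$-th singular value of $\Psi_\Gamma J^{-1}\Psi_\Gamma^{\mathsf T}$ is at least $\tau/(2\theta^2)\ge1/\theta$. So $\Psi_\Gamma=UP$, where $U$ is an isometry, $P$ is an invertible $r\times r$ matrix, and $\|(P^{\mathsf T})^{-1}JP^{-1}\|\le\theta$. Writing $\psi^\xi=\tilde G\phi_1$, we obtain
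$$\xi\text{ bad}\quad\Longrightarrow\quad1_\Gamma\psi^\xi\ne0\quad\text{and}\quad|J_{11}(\xi)|\le\theta\|1_\Gamma\psi^\xi\|^2.\tag{6}$$

**Step 3: flipping one coin.** For $a\in\Gamma$, let $\xi^a$ be $\xi$ with the coin at $a$ flipped. Put
$$q_a^e=V_a^e+2d-z,\qquad q_a=q_a^{\xi_a},\qquad\kappa_a=1+\min_e|q_a^e|.$$
Since $\Gamma$ is disjoint from $\partial\Omega_j$, we have $q_a\psi^\xi(a)=(A\psi^\xi)(a)$. Define
$$g_a(\xi)=\frac{(1+|q_a|)\,|\psi^\xi(a)|}{\kappa_a}=\frac{|\psi^\xi(a)|+|(A\psi^\xi)(a)|}{\kappa_a}\ \ge\ |\psi^\xi(a)|.$$
These weights are what allow $V_a^1-V_a^0$ to be arbitrarily large. We claim that
$$g_a(\xi^a)\approx g_a(\xi),\qquad\|g(\xi^a)\|_2\approx\|g(\xi)\|_2,\qquad|J_{11}(\xi)-J_{11}(\xi^a)|\gtrsim g_a(\xi)^2.\tag{7}$$

Let $G^\circ$ be the inverse of $T+W$ with the site $a$ deleted, and let $\chi=(A\delta_a)^{\mathsf T}G^\circ A\delta_a$. Neither depends on $\xi_a$. The Schur complement formula gives
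$$\psi^\xi=G^\circ\phi_1+\psi^\xi(a)(\delta_a+G^\circ A\delta_a),\qquad(q_a-\chi)\psi^\xi(a)=(AG^\circ\phi_1)(a).\tag{8}$$
The site $a$ and its neighbours are free. So $|\chi|\le4dM$ and $|q_a-\chi|=|\tilde G(a,a)|^{-1}\ge1/(2M)$. Therefore $|q_a-\chi|\approx1+|q_a|$, and the second identity in (8) gives the first part of (7).

The first identity in (8) now gives $\|1_F(\psi^\xi-\psi^{\xi^a})\|\lesssim g_a(\xi)$. By the second formula for $g$, we get $\|g(\xi)-g(\xi^a)\|_2\lesssim g_a(\xi)$. This and its counterpart with $\xi,\xi^a$ exchanged prove the second part.

Finally, put $v=V_a^1-V_a^0\ge\delta/2$. The resolvent identity and the symmetry of $\tilde G$ give
$$|J_{11}(\xi)-J_{11}(\xi^a)|=v\,|\psi^\xi(a)|\,|\psi^{\xi^a}(a)|\ge\frac{v\kappa_a}{v+\kappa_a}\,g_a(\xi)g_a(\xi^a).$$
The fraction is at least $\delta/4$, which proves the third part.

**Step 4: comparing bad and good configurations.** Put $\pi_a(\xi)=g_a(\xi)^2/\|g(\xi)\|_2^2$, with $\pi_a=0$ if $g=0$. If both $\xi$ and $\xi^a$ are bad, then (6) and (7) give $\pi_a(\xi)\lesssim\theta$. Since $|\Gamma|\le L^C$, every bad $\xi$ satisfies
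$$\sum_{a:\ \xi^a\text{ good}}\pi_a(\xi)\ge\tfrac12.$$
By (1) and (7), $\mathbb P(\xi)\pi_a(\xi)\lesssim\mathbb P(\xi^a)\pi_a(\xi^a)$. Therefore
$$\mathbb P(\text{bad})\le2\sum_{\xi\text{ bad}}\ \sum_{a:\ \xi^a\text{ good}}\mathbb P(\xi)\pi_a(\xi)\lesssim\sum_{\xi'\text{ good}}\mathbb P(\xi')\sum_a\pi_a(\xi')\le\mathbb P(\text{good}).$$
Thus $\mathbb P(\text{good})\ge M^{-C}\ge L^{-1/2}$, which proves the claim. ∎

## 5. The fixed-energy estimate

**Lemma 6.** Let $z\in\mathcal U$ and $k\ge0$. Suppose that $\operatorname{dist}(x,X)>L_{k+1}$, or that $X$ has radius at most $L_k$. Then $\mathbb P(x\in B_{k+1})\le2e^{-L_k}$.

*Proof.* By locality, the first case reduces to $X=\varnothing$. So assume that $X$ is empty or has radius at most $L=L_k$. By (I2) or by induction on $k$, every site at distance more than $L$ from $X$ lies in $B_k$ with probability at most $L^{-\alpha d-1}$.

By Proposition 5, the probability that $x$ lies in a small unscreened cluster is at most $e^{-L}$.

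If $x$ lies in a cluster that is not small, then $Q(x,L_{k+1})$ contains more than $n=L^{d+2}$ points of $B_k$. At most $(4L+1)^d$ of them are within distance $L$ of $X$. Among the others we can choose $L$ points at mutual distances greater than $2L$. By locality and a union bound, this has probability at most
$$\big((2L^\alpha+1)^dL^{-\alpha d-1}\big)^L\le e^{-L}.\qquad∎$$

Fix $k\ge1$ and put $X_y=Q(y,14L_k)$. Let $\mathcal O(y)$ consist of the following sets, for $0\le j\le2L_k$:

* the balls $Q(y,j)$;
* the balls $\{\rho_k(y,\cdot)\le j\}$ produced by the construction with $X=\varnothing$, as $z$ ranges over the upper half-plane.

By Lemma 3, these sets lie in $Q(y,12L_k)$. Those of the second kind are determined by $Z_k\cap Q(y,13L_k)$. Thus $\mathcal O(y)$ depends only on $\omega_{X_y}$.

**Lemma 7.** $|\mathcal O(y)|\le\exp(C(\log L_k)^2)$.

*Proof.* We use Warren's bound in the form given in [PR]: $s$ real polynomials of degree at most $s'$ in two variables realize at most $C(ss')^2$ sign vectors in $\{-,0,+\}^s$.

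Fix $\omega$ and let $N=|X_y|$. We count the possible restrictions of $(B_j,Z_j)$ to $Q(y,14L_k-L_j)$ as $z$ varies. For $j=0$ there are at most $8N+1$.

Given the restriction at level $j$, the next one is determined by at most $N$ specified tests $\|R(K)\|_{HS}^2\le L_j^{-2}$. Multiply each test by
$$|\det(H_{\Omega(K)}-z)\det(H_{\Omega(K)\setminus K}-z)|^2.$$
It becomes a polynomial inequality of degree at most $4N$ in $(\operatorname{Re}z,\operatorname{Im}z)$. So each level multiplies the count by at most $CN^4$. Since $k\le\log L_k$, the lemma follows. ∎

**Proposition 8.** Let $z\in\mathcal U$ and $|x-y|\ge L_{k+3}$. Run the construction with $X=X_x$, and let $\mathcal G(z,x,y)$ be the event
$$B_j\cap Q(y,10L_{j+1})=\varnothing\qquad\text{for all }j\ge k.$$
Given $\omega_{X_x}$, it has probability at least $1-e^{-L_{k-1}/2}$. On this event, the set $Z=\bigcup_jZ_j$ satisfies:

**(G1)** $\|1_{Z^c}(H-z)^{-1}1_{Z^c}\|\le M$.

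**(G2)** $\rho_Z(y,b)\ge|b-y|/8-L_k$ for all $b$.

**(G3)** $\{\rho_Z(y,\cdot)\le j\}\in\mathcal O(y)$ for $0\le j\le2L_k$.

*Proof.* Use the first case of Lemma 6 for $B_k$ and $B_{k+1}$, and the second case for $B_j$ with $j\ge k+2$. The probability of failure is at most
$$\sum_{j\ge k}(20L_{j+1}+1)^d\,2e^{-L_{j-1}}\le e^{-L_{k-1}/2}.$$

Now assume that the event holds. For finitely supported $u$, we have $G_{B_j^c}(H-z)u=u$ for all large $j$. Such $u$ form a core for $H$, so $G_{B_j^c}\to(H-z)^{-1}$ strongly. Thus (3) gives (G1).

The set $Z_{i+1}\setminus Z_i$ lies within distance $L_{i+1}$ of $B_i$. Hence $Z$ and $Z_j$ agree on $Q(y,9L_{j+1})$ for all $j\ge k$. With $j=k$, this and locality give (G3).

For (G2), put $s=|b-y|$ and take the least $j\ge k$ with $s\le8L_{j+1}$. Stop any path from $y$ to $b$ when it first reaches distance $s$ from $y$. By Lemma 3 it has cost at least $s/4-L_j$. Either $j=k$ or $L_j<s/8$, and (G2) follows in both cases. ∎

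## 6. Eliminating the energy

For $\lambda\in\mathbb R$ and $\operatorname{Im}z>0$, put
$$w_\lambda(z)=\frac{|\lambda-z|^2}{\operatorname{Im}z}\ \ge\ |\lambda-z|>0.$$
For a finite set $\Omega$ and a function $u$ with $1_\Omega u\ne0$, put
$$h_\Omega(u)=\|1_\Omega u\|^{-2}\sum_{a\in\Omega,\ b\notin\Omega,\ |a-b|=1}\big(|u(a)|^2+|u(b)|^2\big).$$

**Lemma 9 (a list of energies).** Let $|\Omega|=N$. There is a set $\mathcal L(\Omega)$ of at most $6N^3$ points of the upper half-plane, depending only on $V|_\Omega$, with the following property. If a real function $u$ solves $Hu=\lambda u$ on $\Omega$ and $1_\Omega u\ne0$, then
$$\min_{z\in\mathcal L(\Omega)}w_\lambda(z)\le5h_\Omega(u).$$

*Proof.* Consider all such pairs $(\lambda,u)$, with $u$ defined on $\Omega\cup\partial\Omega$ and $\|1_\Omega u\|=1$. The sublevel sets of $h=h_\Omega$ are compact.

Also $h>0$. Otherwise $1_\Omega u$ would be a finitely supported solution on all of $\mathbb Z^d$. If $a$ is a point of its support with maximal first coordinate, the equation at $a+e_1$ then gives $u(a)=0$, a contradiction.

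For any two pairs, Green's identity and the Cauchy–Schwarz inequality give
$$|\lambda-\lambda'|\,|\langle u,u'\rangle_\Omega|\le\sqrt{h(u)h(u')}.\tag{9}$$

Choose pairs $(\lambda_p,u_p)$ successively. At each stage, minimize $h$ subject to $|\langle u,u_{p'}\rangle_\Omega|\le1/(2N)$ for all earlier $p'$. At most $N$ pairs are chosen, since the Gram matrix of $N+1$ such vectors would be strictly diagonally dominant. Write $h_p=h(u_p)$. The list consists of the points
$$\lambda_p+iN^2h_p\qquad\text{and}\qquad\lambda_p+lh_p+ih_p\quad(l\in\mathbb Z,\ |l|\le2N^2).$$

Given $(\lambda,u)$, take the first $p$ with $|\langle u,u_p\rangle_\Omega|>1/(2N)$. Then $h_p\le h:=h(u)$, and (9) gives $|\lambda-\lambda_p|^2\le4N^2hh_p$.

If $h\ge N^2h_p$, the first point has $w_\lambda\le4h+h$. Otherwise $|\lambda-\lambda_p|\le2N^2h_p$, and one of the other points has $w_\lambda\le2h_p\le2h$. ∎

Put $\mathcal L(y)=\bigcup_{\Omega\in\mathcal O(y)}\mathcal L(\Omega)$. This list depends only on $\omega_{X_y}$, and Lemma 7 gives
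$$|\mathcal L(y)|\le e^{L_{k-1}/4}.\tag{10}$$
We break ties in Lemma 9 lexicographically. All the definitions are then semialgebraic in $\omega_{X_y}$, so the list is measurable.

From now on, a *solution* is a nonzero real function satisfying $H\psi=\lambda\psi$ on $\mathbb Z^d$, with $\lambda\in I$. Call $y$ a *$k$-peak* of $\psi$ if
$$|\psi(b)|\le e^{m(L_k+|b-y|)}|\psi(y)|\qquad\text{for all }b.$$

**Lemma 10 (improving an approximation).** Let $y$ be a $k$-peak of a solution with energy $\lambda$.

1. Some $z'\in\mathcal L(y)$ has $w_\lambda(z')\le1/(8M)$.
2. If $z$ and $Z$ satisfy (G1)–(G3), then some $z'\in\mathcal L(y)$ has $w_\lambda(z')\le w_\lambda(z)/2$.

*Proof.* Let $Z$ be any set satisfying (G2) and (G3). Write $L=L_k$, $F=Z^c$, $\rho=\rho_Z(y,\cdot)$, $\Omega_j=\{\rho\le j\}$ and $\varphi=e^{-t\rho}\psi$.

If $\rho(b)>L$, then (G2) gives $L+|b-y|\le17\rho(b)$. Since $t=34m$,
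$$|\varphi(b)|\le e^{-m(L+|b-y|)}|\psi(y)|.$$
The sum of $|\varphi(b)|^2$ over these $b$ is at most $|\psi(y)|^2=|\varphi(y)|^2$. Thus $\varphi\in\ell^2$ and $\|\varphi\|^2\le2\|1_{\Omega_L}\varphi\|^2$. As $tL\ge1$,
$$\sum_{j=0}^{2L}e^{-2tj}\|1_{\Omega_j}\psi\|^2\ge\|1_{\Omega_L}\varphi\|^2\sum_{l=0}^Le^{-2tl}\ge\frac{\|\varphi\|^2}{8t}.$$

A bond leaves at most one of the sets $\Omega_j$. If it leaves $\Omega_j$, its endpoints lie in $F$ and have $\rho=j$ and $\rho=j+1$. Hence
$$\sum_{j=0}^{2L}e^{-2tj}\|1_{\Omega_j}\psi\|^2\,h_{\Omega_j}(\psi)\le4d\,\|1_F\varphi\|^2.$$
So $h_{\Omega_j}(\psi)\le32dt\,\|1_F\varphi\|^2/\|\varphi\|^2$ for some $j\le2L$. By (G3) and Lemma 9, some $z'\in\mathcal L(y)$ satisfies
$$w_\lambda(z')\le\frac1{8M}\,\frac{\|1_F\varphi\|^2}{\|\varphi\|^2}.\tag{11}$$
Taking $Z=\varnothing$ proves part 1.

For part 2, write $e^{-t\rho}He^{t\rho}=H+W$. As in Lemma 4, $W=1_FW1_F$ and $\|W\|\le1/(2M)$. The equation $(H+W)\varphi=\lambda\varphi$ shows that $\varphi$ is in the domain of $H$. With $G=(H-z)^{-1}$, it gives
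$$\varphi=(\lambda-z)G\varphi-GW\varphi.$$
Since $GG^*=\operatorname{Im}G/\operatorname{Im}z$, (G1) implies $\|1_FG\|^2\le M/\operatorname{Im}z$. Therefore
$$\|1_F\varphi\|\le\sqrt{Mw_\lambda(z)}\,\|\varphi\|+\tfrac12\|1_F\varphi\|.$$
So $\|1_F\varphi\|^2\le4Mw_\lambda(z)\|\varphi\|^2$, and (11) gives part 2. ∎

**Proposition 11.** Let $k\ge1$ and $|x-y|\ge L_{k+3}$. Outside an event of probability at most $2e^{-L_{k-1}/4}$, no solution has $k$-peaks at both $x$ and $y$.

*Proof.* The list $\mathcal L(x)$ is fixed once $\omega_{X_x}$ is given, and likewise for $y$. By Proposition 8 and (10), outside an event of the stated probability:

* $\mathcal G(z,x,y)$ holds for all $z\in\mathcal L(x)\cap\mathcal U$;
* $\mathcal G(z,y,x)$ holds for all $z\in\mathcal L(y)\cap\mathcal U$.

Suppose that a solution with energy $\lambda$ has both peaks. Let $z$ minimize $w_\lambda$ on the finite set $\mathcal L(x)\cup\mathcal L(y)$. By symmetry, assume $z\in\mathcal L(x)$.

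Lemma 10(1) gives $|\lambda-z|\le1/(8M)$, so $z\in\mathcal U$. Lemma 10(2) then gives $z'\in\mathcal L(y)$ with $w_\lambda(z')\le w_\lambda(z)/2$. This contradicts minimality. ∎

## 7. Proof of Theorem 1

**Proof of (L1).** By Proposition 11 and the Borel–Cantelli lemma, the following holds almost surely. For every $x$ and all sufficiently large $k$, no solution has $k$-peaks at $x$ and at a point $y$ with $L_{k+3}\le|x-y|<L_{k+4}$.

Let $\psi$ be a polynomially bounded solution, and choose $x$ with $\psi(x)\ne0$. Then $x$ is a $k$-peak for all large $k$. So there is $r$ such that every $y\notin Q(x,r)$ has a point $b$ with
$$|\psi(b)|>e^{m(1+|b-y|)}|\psi(y)|.$$
Start from any $y$ with $\psi(y)\ne0$ and iterate this choice. After $i$ steps we reach a point $y_i$ with
$$|\psi(y_i)|\ge e^{m(i+|y_i-y|)}|\psi(y)|.$$
By the polynomial bound, the iteration must stop, and it can stop only in $Q(x,r)$. Hence
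$$|\psi(y)|\le e^{-m(|y-x|-r)}\max_{Q(x,r)}|\psi|.$$

For any real potential, spectrally almost every energy has a nonzero polynomially bounded generalized eigenfunction. We recall the standard argument. Let $\nu_{xy}$ be the spectral measures of the pairs $\delta_x,\delta_y$, and put $c_x=(1+|x|)^{-d-1}$ and $\nu=\sum_xc_x\nu_{xx}$. For $\nu$-almost every $\lambda$, the functions $x\mapsto(d\nu_{xy}/d\nu)(\lambda)$ are real, solve the eigenvalue equation, are bounded by $(c_xc_y)^{-1/2}$, and are not all zero.

Thus $\nu$-almost every energy in $I$ is an eigenvalue. There are only countably many eigenvalues, so the spectrum in $I$ is pure point. The decay estimate applies to the real and imaginary parts of every eigenfunction.

**Proof of (L2).** Let $(\psi_i)$ be a real orthonormal eigenbasis of the range of $1_I(H)$. The supremum in (L2) is at most
$$\sum_i|\psi_i(x)\psi_i(y)|\le1.$$
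By adjusting $C$, we may assume that $2L_{k+3}\le|x-y|<2L_{k+4}$ for some $k\ge1$.

By Proposition 11, the following holds outside an event of probability $e^{-L_{k-1}/5}$. For every $j\ge k$, no solution has two $j$-peaks in $Q(x,2L_{j+4})$ at distance at least $L_{j+3}$. Assume this.

Let $x_i$ be a maximum point of $|\psi_i|$. It is a $j$-peak for every $j$. Any point where $|\psi_i|\ge e^{-mL_j}$ is also a $j$-peak.

We first count the indices $i$ with $x_i\in Q(x,L_{j+4})$, for $j\ge k$. For such $i$ and $l>j$, we have $|\psi_i(b)|\le e^{-mL_l}$ whenever $2L_{l+3}<|b-x|\le2L_{l+4}$. So at least half of the squared norm of $\psi_i$ lies in $Q(x,2L_{j+4})$. By Bessel's inequality, there are at most $2|Q(x,2L_{j+4})|$ such indices.

The points $x$ and $y$ are not both $k$-peaks, so $|\psi_i(x)\psi_i(y)|\le e^{-mL_k}$ for every $i$. If $L_{j+3}<|x_i-x|\le L_{j+4}$ with $j>k$, then $x$ is not a $j$-peak, so $|\psi_i(x)|\le e^{-mL_j}$. Therefore
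$$\sum_i|\psi_i(x)\psi_i(y)|\le\sum_{j\ge k}2|Q(x,2L_{j+4})|\,e^{-mL_j}\le e^{-L_{k-1}}.$$

The expectation in (L2) is thus at most $2e^{-L_{k-1}/5}$. Since $L_{k-1}\ge(|x-y|/2)^{\alpha^{-5}}$, (L2) holds with $\gamma=\alpha^{-6}$. ∎
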